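\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zhat}{\hat{\Z}}
\newcommand{\Kbar}{\bar{K}}
\newcommand{\Qbar}{\bar{\Q}}
\newcommand{\geo}{\mathrm{geo}}
\newcommand{\Fdiv}{F^{\mathrm{div}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\title{The Geyer--Jarden conjecture in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a finitely generated field of positive characteristic and $L$ the fixed field of $e$ random $K$-automorphisms of its algebraic closure.
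If $e \geq 2$, we show that with probability~$1$ every abelian variety over $L$ has only finitely many $L$-rational torsion points.
If $e = 1$, then with probability~$1$ every non-zero abelian variety over $L$ has a rational point of order $\ell$ for infinitely many primes~$\ell$.
Together with the known results in characteristic zero, this proves a conjecture made by Geyer and Jarden in 1978.
Both statements extend to the \'etale cohomology of smooth projective varieties.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a field which is finitely generated over its prime field, and equip $\Gal(K) = \Aut(\Kbar/K)$ with its Haar measure.
For $\sigma = (\sigma_1, \dotsc, \sigma_e) \in \Gal(K)^e$, let $\Kbar(\sigma)$ be the subfield of $\Kbar$ fixed by all the~$\sigma_i$.
This paper is about the torsion of abelian varieties over $\Kbar(\sigma)$, for $\sigma$ outside a set of measure zero.
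We will prove two theorems.

\begin{theorem} \label{thm:main-abelian}
Let $K$ be a finitely generated field of characteristic $p > 0$ and let $e \geq 1$.
For almost all $\sigma \in \Gal(K)^e$, every non-zero abelian variety $A$ over $\Kbar(\sigma)$ has the following properties.
\begin{enumerate}[(a)]
\item If $e = 1$, then $A(\Kbar(\sigma))$ contains a point of order $\ell$ for infinitely many primes~$\ell$.
\item If $e \geq 2$, then the torsion subgroup of $A(\Kbar(\sigma))$ is finite.
\item For every prime $\ell$, the group $A(\Kbar(\sigma))[\ell^\infty]$ is finite.
\end{enumerate}
\end{theorem}

\begin{theorem} \label{thm:main-cohomology}
Let $K$ and $e$ be as above.
For almost all $\sigma \in \Gal(K)^e$, every smooth projective variety $X$ over $\Kbar(\sigma)$ and all integers $i, j$ with $i \neq 2j$, the group
\[ \bigoplus_{\ell \neq p} H^i(X_{\Kbar}, \Q_\ell/\Z_\ell(j))^\sigma \]
is finite if $e \geq 2$.
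If $e = 1$ and the $i$-th Betti number of $X$ is non-zero, then this group contains an element of order $\ell$ for infinitely many primes~$\ell$.
\end{theorem}

Both theorems come from statements about families of mod~$\ell$ representations which we call Weil systems.
These statements are Theorems~\ref{thm:system-finite} and~\ref{thm:system-infinite}.

Geyer and Jarden~\cite{GJ} proved (a), (b) and~(c) for elliptic curves, with $K$ of any characteristic, and conjectured that they hold for all abelian varieties.
Jacobson and Jarden proved the conjecture for finite~$K$~\cite{JJ84}, and later proved (c) in general and (b) in characteristic zero~\cite{JJ01}.
Part~(a) is due to Zywina~\cite{Zyw} for number fields and to Jarden and Petersen~\cite{JP} for all $K$ of characteristic zero.
Thus Theorem~\ref{thm:main-abelian} completes the proof of the conjecture.

In positive characteristic, Arias-de-Reyna, Gajda and Petersen~\cite{AGP} proved the conjecture for abelian varieties whose mod~$\ell$ monodromy contains the full symplectic group for all large~$\ell$.
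Hui and Zhou~\cite{HZ} have recently treated the infinitude of torsion, which is the subject of~(a), for non-CM abelian varieties.
We claim no priority for the cases of~(a) covered by their work, which we do not use.
Our principal contribution is~(b), together with Theorem~\ref{thm:main-cohomology}.
As far as we know, (b) was open for general abelian varieties over every infinite $K$ of positive characteristic.

\vskip 1em

As in all of the earlier proofs known to us, we apply the Borel--Cantelli lemma to the events ``$\sigma$ fixes a point of order~$\ell$''.
In characteristic zero, Serre's theorem on homotheties shows that one automorphism fixes such a point with probability $O(1/\ell)$, and (b) follows by squaring this estimate.
Serre's theorem is false in characteristic~$p$.
Furthermore the geometric monodromy representation may have the weight zero, in which case every element of the connected monodromy group has a fixed vector.

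We therefore consider two automorphisms at once.
The main point is Proposition~\ref{prop:codim-two}: if a semisimple group has no invariants in a representation, then the pairs of elements with a common fixed vector have codimension at least~$2$, and the same holds in any pair of cosets of the group in its normaliser.
Theorems of Cadoret--Tamagawa and Nori allow us to turn this into a probability estimate~$O(1/\ell^2)$.

The codimension~$2$ cannot be improved, and the condition $i \neq 2j$ cannot be removed from Theorem~\ref{thm:main-cohomology}.

\vskip 1em

By the Merkurjev--Suslin theorem, Bloch's map embeds the $\ell$-primary torsion of $\CH^2(X_{\Kbar})$ equivariantly in $H^3(X_{\Kbar}, \Q_\ell/\Z_\ell(2))$ for $\ell \neq p$ (see~\cite{CSS}).
So Theorem~\ref{thm:main-cohomology} has the following consequence.

\begin{corollary}
Let $K$ be as above and $e \geq 2$.
For almost all $\sigma \in \Gal(K)^e$ and every smooth projective variety $X$ over $\Kbar(\sigma)$, the prime-to-$p$ torsion of $\CH^2(X_{\Kbar})^\sigma$ is finite.
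\end{corollary}

\vskip 1em

Section~\ref{sec:definitions} defines Weil systems, reduces the main theorems to them, and attaches to a Weil system a semisimple group in characteristic zero.
Section~\ref{sec:upper} contains the upper bound needed for $e \geq 2$, and section~\ref{sec:lower} the lower bound needed for $e = 1$.
These two sections are independent of each other.
The examples in section~\ref{sec:examples} justify the remarks above on sharpness and on the failure of the characteristic zero argument.

\section{Weil systems: Definitions} \label{sec:definitions}

We isolate the two properties of mod~$\ell$ cohomology on which the proofs depend, and recall the results from the literature which we will need.

Let $k$ be the algebraic closure of $\F_p$ in $K$, and let $S$ be a smooth geometrically connected variety over $k$ with function field~$K$.
The fundamental group $\pi = \pi_1(S)$ is a quotient of $\Gal(K)$.
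There is an exact sequence
\[ 1 \to \pi^\geo \to \pi \xrightarrow{\deg} \Gal(k) = \Zhat \to 0. \]
By a \emph{Frobenius element} of $\pi$ we mean a conjugate of a positive power of the arithmetic Frobenius at a closed point of~$S$.
We use the Chebotarev density theorem in the following form (see \cite{KS}~Section~9.7):
\begin{enumerate}
\item[(Ch)] for each open subgroup $\pi' \subset \pi$ there is an $m_0$ such that, whenever $g \in \pi$ and $\deg g$ is an integer $m \geq m_0$, the coset $g\pi'$ contains a Frobenius element of degree~$m$.
\end{enumerate}
In particular the Frobenius elements are dense in~$\pi$.

\begin{definition}
A \emph{Weil system} of rank $n \geq 1$ is a family of continuous semisimple representations $\rho_\ell : \pi \to \GL(V_\ell)$ of dimension $n$ over $\F_\ell$, indexed by all but finitely many primes $\ell \neq p$, which satisfies the following conditions:
\begin{enumerate}[(i)]
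\item for each Frobenius element $y$ there is a monic polynomial $P_y$ with coefficients in $\Z[1/p]$, none of whose roots is a root of unity, which reduces to the characteristic polynomial of $\rho_\ell(y)$ for every~$\ell$;
\item there is an open subgroup $\Pi$ of $\pi^\geo$, normal in $\pi$, such that for every $\ell$ the group $\rho_\ell(\Pi)$ is generated by its elements of order~$\ell$.
\end{enumerate}

We write $\Gamma_\ell = \rho_\ell(\pi)$ and $N_\ell = \rho_\ell(\Pi)$; the group $N_\ell$ may be trivial.
We decompose $V_\ell = V_\ell^0 \oplus V_\ell^1$ as a $\pi$-module, where $V_\ell^0$ is the space of $N_\ell$-invariants.
\end{definition}

We may always discard finitely many primes.
The group $\pi/\Pi$ is an extension of $\Zhat$ by a finite group, so its centre is open.
Hence every Frobenius element has a power $z$ which is central in $\pi/\Pi$, and such a $z$ topologically generates an open subgroup of $\pi/\Pi$ isomorphic to~$\Zhat$.

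\subsection*{The cohomology of a smooth projective variety}

Let $X$ be smooth and projective over $K$ and let $i \neq 2j$.
After shrinking $S$, we can extend $X$ to a smooth projective $S$-scheme.
By Gabber~\cite{Gab}, the $\Z_\ell$-cohomology of $X_{\Kbar}$ is torsion-free for large~$\ell$.
For these $\ell$, the group $H^i(X_{\Kbar}, \F_\ell(j))$ is both the reduction of $H^i(X_{\Kbar}, \Z_\ell(j))$ and the $\ell$-torsion subgroup of $H^i(X_{\Kbar}, \Q_\ell/\Z_\ell(j))$.
Let $V_\ell$ be its semisimplification.

If the $i$-th Betti number is non-zero, then the $V_\ell$ form a Weil system.
Condition~(i) is Deligne's theorem~\cite{Del}: the roots of $P_y$ are Weil numbers of weight $2j - i \neq 0$.
Cadoret and Tamagawa~\cite{CT} proved that there is an open subgroup $\Pi_0$ of $\pi^\geo$ whose image in $\GL(H^i(X_{\Kbar}, \F_\ell))$ is generated by elements of order $\ell$ for all large~$\ell$.
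Choose an open subgroup $\Pi$ of $\Pi_0$ which is normal in~$\pi$.
It has the same image as $\Pi_0$ when $\ell > [\Pi_0 : \Pi]$, and this gives~(ii).

In particular, the semisimplifications of $A[\ell] = H^1(A^\vee_{\Kbar}, \F_\ell(1))$ form a Weil system for every non-zero abelian variety $A$ over~$K$.

\subsection*{Reduction of the main theorems to Weil systems}

A variety over $\Kbar(\sigma)$ is defined over a finite extension $K'$ of $K$ such that $\sigma \in \Gal(K')^e$.
There are only countably many such fields and varieties.
So it suffices to prove Theorems~\ref{thm:main-abelian} and~\ref{thm:main-cohomology} for one variety, defined over $K$, and one pair $(i,j)$.

For completeness we recall why each primary component is almost surely finite (compare~\cite{JJ01}).
The image of $\pi$ in $\GL(H^i(X_{\Kbar}, \Q_\ell(j)))$ is a compact $\ell$-adic Lie group.
The analytic function $\det(1-g)$ on this group is non-zero on the dense set of Frobenius elements, so its zero set has measure zero.
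If $\sigma_1$ is outside the zero set, then $H^i(X_{\Kbar}, \Q_\ell/\Z_\ell(j))^{\sigma_1}$ is finite.
The same argument applies to $\varprojlim A(\Kbar)[p^m]$.
This is a representation of $\pi$ once $S$ is so small that the $p$-rank of $A$ is constant, and the eigenvalues of a Frobenius element $y$ on it are among the roots of~$P_y$.
This proves Theorem~\ref{thm:main-abelian}(c).

If $\sigma$ fixes a non-zero vector in a mod~$\ell$ representation, then it fixes one in the semisimplification.
When $e = 1$ the converse is also true.
Hence the remaining assertions of Theorems~\ref{thm:main-abelian} and~\ref{thm:main-cohomology} follow from Theorems~\ref{thm:system-finite} and~\ref{thm:system-infinite}.

\subsection*{The semisimple group attached to a Weil system}

In order to get estimates which are uniform in $\ell$, we use Nori's theory over a pseudofinite field, in the manner of Hrushovski and Pillay~\cite{HP}.
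Fix a Weil system and a non-principal ultrafilter on its set of primes.
We say that a statement holds for \emph{most}~$\ell$ if it holds on a set belonging to the ultrafilter.
Let $F$, $\Omega$, $V$, $V^1$, $\Gamma$ and $N$ be the ultraproducts of $\F_\ell$, $\bar{\F}_\ell$, $V_\ell$, $V_\ell^1$, $\Gamma_\ell$ and $N_\ell$ respectively.
Then $F \subset \Omega$ are fields of characteristic zero, $\Omega$ is algebraically closed, and $V$ is a semisimple $\Gamma$-module of dimension $n$ over~$F$.
There is a diagonal homomorphism $\pi \to \Gamma$, and a Frobenius element $y$ acts on $V$ with characteristic polynomial~$P_y$.

\begin{lemma} \label{lem:nori}
There is a connected semisimple $F$-subgroup $H$ of $\GL(V)$, normalised by $\Gamma$, such that $N$ is a Zariski dense normal subgroup of finite index in~$H(F)$.
\end{lemma}

\begin{proof}
For large $\ell$, let $H_\ell \subset \GL(V_\ell)$ be the algebraic group generated by the one-parameter subgroups $t \mapsto \exp(t \log x)$, where $x$ runs over the elements of order $\ell$ in~$N_\ell$.
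By \cite{Nor}~Theorem~B and Remark~3.6, $N_\ell$ is the subgroup of $H_\ell(\F_\ell)$ generated by all elements of order $\ell$, and its index is at most~$2^{n-1}$.

The group $H_\ell(\bar{\F}_\ell)$ is a product of at most $2n^2$ of these one-parameter subgroups (\cite{Bor}~Proposition~2.2 and its proof).
So the ultraproduct of the $H_\ell(\bar{\F}_\ell)$ is the image of a polynomial map
\[ \Omega^m \to \GL(V \otimes \Omega), \qquad (t_1, \dotsc, t_m) \mapsto \exp(t_1 X_1) \dotsm \exp(t_m X_m), \]
where the $X_r$ are nilpotent endomorphisms of~$V$.
A constructible subgroup is closed, so this image is $H(\Omega)$ for a connected $F$-group~$H$.
The group $H(F)$ is the ultraproduct of the $H_\ell(\F_\ell)$, so it contains $N$ as a normal subgroup of finite index.
Also $N$ contains the image of $F^m$, which is Zariski dense.
Since $\Gamma$ normalises $N$, it normalises~$H$.

By Clifford's theorem $V_\ell$ is a semisimple $N_\ell$-module.
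Hence $V$ is semisimple under $N$, and therefore under~$H$.
So $H$ is reductive.
Being generated by unipotent elements, it is semisimple.
\end{proof}

It follows that $H$ has no non-zero invariants in $V^1 \otimes \Omega$.
It also follows that $N$ contains every divisible subgroup of $H(F)$, and in particular every unipotent element of~$H(F)$.

An affine variety $Y$ over $F$ comes from varieties $Y_\ell$ over $\F_\ell$, defined by a bounded number of equations of bounded degree.
By Lang--Weil~\cite{LW}, for most $\ell$ we have
\[ \lvert Y_\ell(\F_\ell) \rvert \ll \ell^{\dim Y}, \]
and the reverse inequality holds if $Y$ is geometrically irreducible.
Here and below the implied constants do not depend on~$\ell$.
The upper bound holds uniformly for the fibres of a morphism.
In particular $\lvert N_\ell \rvert \asymp \ell^{\dim H}$ for most~$\ell$.

\section{Upper bound for pairs with a fixed vector} \label{sec:upper}

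In this section we prove the finiteness statement for $e \geq 2$.
We begin with the geometric estimate.
When two elements generate a reductive group it is a tangent space calculation, of the kind familiar from the deformation theory of representations of discrete groups.
Otherwise the two elements normalise a parabolic subgroup, and only a factor of type $A_1$ needs attention.

\begin{proposition} \label{prop:codim-two}
Let $W$ be a finite-dimensional vector space over an algebraically closed field of characteristic zero.
Let $H \subset \GL(W)$ be a connected semisimple group such that $W^H = 0$, and let $g_1, g_2 \in \GL(W)$ normalise~$H$.
Then the closed set
\[ Z = \{ (a,b) \in g_1 H \times g_2 H \mid av = bv = v \text{ for some } v \neq 0 \} \]
has dimension at most $2 \dim H - 2$, or is empty.
\end{proposition}

\begin{proof}
Let $M$ be the Zariski closure of the group generated by $g_1$, $g_2$ and~$H$.
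A pair which fixes a non-zero vector of $W$ fixes one in some composition factor of the $M$-module~$W$.
The group $H$ has no invariants in these factors, and the map from $H$ onto its image in each of them has equidimensional fibres.
So we may assume that $W$ is irreducible under~$M$.
Then $M$ is reductive, though perhaps not connected, and $H \neq 1$.

Suppose that $Z$ has an irreducible component $D$ of codimension at most~$1$, and give it the reduced structure.
Let $D^\circ$ be the dense open set of smooth points of $D$ at which the space of common fixed vectors has minimal dimension.
Over $D^\circ$ these spaces form a vector bundle.
For $(a,b) \in D^\circ$, let $L_{a,b}$ be the Zariski closure of the group generated by $a$ and~$b$.

\medskip
\noindent\textit{Case 1. Some $L_{a,b}$ is reductive.}
Let $v \neq 0$ be fixed by $a$ and~$b$.
Let $\mathfrak{h}$ be the Lie algebra of $H$ and put $W' = \mathfrak{h}v$.
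Since $H$ does not fix $v$, nor does one of the subgroups of type $A_1$ attached to the roots of~$H$.
A connected subgroup of dimension~$2$ in a group of type $A_1$ is a Borel subgroup, and a vector fixed by a Borel subgroup is fixed by the whole group.
Hence $\dim W' \geq 2$.

Write a tangent vector to $g_1 H \times g_2 H$ at $(a,b)$ as $((1+\varepsilon X)a, (1 + \varepsilon Y)b)$ with $X, Y \in \mathfrak{h}$.
The vector $v$ extends to a local section of the bundle of fixed vectors.
If $(X,Y)$ is tangent to $D$, then differentiating this section gives $w \in W$ such that
\[ Xv = (1-a)w, \qquad Yv = (1-b)w. \]
The subspace $W'$ is stable under the reductive group $L_{a,b}$.
By applying an equivariant projection $W \to W'$, we may take $w \in W'$.
Thus the surjection
\[ \mathfrak{h} \oplus \mathfrak{h} \to W' \oplus W', \qquad (X,Y) \mapsto (Xv, Yv) \]
sends the tangent space of $D$ into a subspace of dimension at most $\dim W'$.
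So $D$ has codimension at least $\dim W' \geq 2$, a contradiction.

\medskip
\noindent\textit{Case 2. No $L_{a,b}$ is reductive.}
Since $L_{a,b}$ surjects onto the reductive group $M/H$, its unipotent radical is contained in~$H$.
Borel and Tits attach to each non-trivial connected unipotent subgroup of $H$ a proper parabolic subgroup, which is preserved by every automorphism of $H$ preserving the unipotent subgroup (\cite{BT}; see also \cite{Hum}~Section~30.3).
Hence every pair in $D^\circ$ normalises a proper parabolic subgroup of~$H$.

Let $\mathcal{P}$ be one of the finitely many conjugacy classes of proper parabolic subgroups.
Consider the triples $(P,a,b) \in \mathcal{P} \times g_1 H \times g_2 H$ such that $a$ and $b$ normalise~$P$.
If there are any, they form a homogeneous bundle over $\mathcal{P}$ with fibre $aP \times bP$.
This is irreducible of dimension $2 \dim H - \dim \mathcal{P}$.
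Its image $Y_{\mathcal{P}}$ in $g_1 H \times g_2 H$ is closed because $\mathcal{P}$ is complete.
Now $D$ is contained in some $Y_{\mathcal{P}}$.
Comparing dimensions, we get $\dim \mathcal{P} = 1$ and $D = Y_{\mathcal{P}}$.

Take a triple $(P,a,b)$ for this class, so that
\[ aP \times bP \subset Z. \tag{$*$} \label{eqn:parabolic} \]
Because $\dim H/P = 1$, the group $P$ contains all the simple factors of $H$ except for one factor $H_1$ of type $A_1$, and $B = P \cap H_1$ is a Borel subgroup of~$H_1$.
The elements $a$ and $b$ normalise $H_1$ and~$B$.
Every automorphism of $H_1$ is inner, so after multiplying $a$ and $b$ by elements of $B$ we may assume that they centralise~$H_1$.

Let $T$ and $T'$ be distinct maximal tori of~$B$.
For $t \in T$, the element $at$ acts as $\chi(t)a$ on the weight space of a character $\chi$ of~$T$.
Hence for general $t$, every vector fixed by $at$ lies in~$W^T$.
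Likewise for general $t' \in T'$, every vector fixed by $bt'$ lies in~$W^{T'}$.
By~\eqref{eqn:parabolic}, some $v \neq 0$ is fixed by both $at$ and~$bt'$.
Since $T$ and $T'$ generate $B$, this vector is fixed by $B$ and therefore by~$H_1$.
But $H_1$ is normal in $M$ and acts non-trivially on the irreducible module $W$, so $W^{H_1} = 0$.
This is again a contradiction.
\end{proof}

\begin{corollary} \label{cor:upper}
For every Weil system there is a constant $C$ such that, for all $\ell$ and all $g_1, g_2 \in \Gamma_\ell$, the proportion of pairs in $g_1 N_\ell \times g_2 N_\ell$ which fix a common non-zero vector of $V_\ell^1$ is at most $C/\ell^2$.
\end{corollary}

\begin{proof}
Let $q_\ell$ be the largest of these proportions for a given $\ell$, attained at $g_{1,\ell}$ and~$g_{2,\ell}$.
If $\ell^2 q_\ell$ is unbounded, choose an ultrafilter along which it tends to infinity.
We get elements $g_1, g_2 \in \Gamma$ and a group $H$ as in Lemma~\ref{lem:nori}.
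The group $H$ acts faithfully and without invariants on $V^1 \otimes \Omega$, so Proposition~\ref{prop:codim-two} applies to this space.
The set $Z$ is defined over $F$ by the vanishing of minors.
By Lang--Weil, for most $\ell$ we have
\[ q_\ell \, \lvert N_\ell \rvert^2 \ll \ell^{2 \dim H - 2} \ll \lvert N_\ell \rvert^2 / \ell^2. \]
This contradicts the choice of ultrafilter.
\end{proof}

\begin{theorem} \label{thm:system-finite}
Let $(V_\ell)$ be a Weil system and $e \geq 2$.
For almost all $\sigma \in \pi^e$, there are only finitely many $\ell$ such that $V_\ell^\sigma \neq 0$.
\end{theorem}

\begin{proof}
By Corollary~\ref{cor:upper}, the probability that $\sigma_1$ and $\sigma_2$ fix a common non-zero vector of $V_\ell^1$ is at most $C/\ell^2$.
By the Borel--Cantelli lemma, almost surely this happens for only finitely many~$\ell$.

It remains to consider~$V_\ell^0$.
The probability that a prime $r$ divides both $\deg \sigma_1$ and $\deg \sigma_2$ is $1/r^2$, so almost surely only finitely many primes do.
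Almost surely $\deg \sigma_1$ also has non-zero image in every~$\Z_r$.
When both conditions hold, $\deg \sigma_1$ and $\deg \sigma_2$ topologically generate an open subgroup of~$\Zhat$.
Then the closed subgroup of $\pi/\Pi$ generated by $\sigma$ has finite index, so it contains the image of a Frobenius element~$y$.
A vector of $V_\ell^0$ which is fixed by $\sigma$ is fixed by~$y$.
If this vector is non-zero, then $\ell$ divides the numerator of~$P_y(1)$.
Since $P_y(1) \neq 0$, there are only finitely many such~$\ell$.
\end{proof}

\section{Lower bound for elements with a fixed vector} \label{sec:lower}

This section is devoted to the following theorem.

\begin{theorem} \label{thm:system-infinite}
Let $(V_\ell)$ be a Weil system.
For almost all $\sigma \in \pi$, there are infinitely many $\ell$ such that $V_\ell^\sigma \neq 0$.
\end{theorem}

There are two cases.
If the groups $N_\ell$ are trivial, then we are close to the case of a finite field treated in~\cite{JJ84}, and we use primitive prime divisors.
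Otherwise we follow Zywina's strategy for number fields~\cite{Zyw}, which is to find a proportion $\gg 1/\ell$ of elements with a fixed vector in every coset, for the primes $\ell$ which split in a suitable number field.
The additional difficulty in characteristic $p$ is that the number of cosets is unbounded.
The next lemma separates the two cases.

\begin{lemma} \label{lem:dichotomy}
Either $N_\ell = 1$ for all $\ell$, or $N_\ell \neq 1$ for all large~$\ell$.
\end{lemma}

\begin{proof}
Suppose that $N_{\ell_0} \neq 1$.
A normal $\ell_0$-subgroup acts trivially on a semisimple module in characteristic $\ell_0$, so there is an $x \in \Pi$ for which $\rho_{\ell_0}(x)$ is not unipotent.
Choose an open subgroup $\pi' \subset \ker \rho_{\ell_0}$ such that $\pi' \cap \pi^\geo \subset \Pi$, and an element $g \in \pi'$ whose degree is a large integer.
By~(Ch) there are Frobenius elements $y \in g\pi'$ and $y' \in xg\pi'$ of the same degree as~$g$.
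They are congruent modulo $\Pi$, and $P_y \neq P_{y'}$ because these polynomials differ modulo~$\ell_0$.
So $\rho_\ell(y) \neq \rho_\ell(y')$ for all large $\ell$, and then $N_\ell \neq 1$.
\end{proof}

\subsection{The case of finite geometric monodromy}

\begin{proposition} \label{prop:trivial-case}
Theorem~\ref{thm:system-infinite} holds if $N_\ell = 1$ for all~$\ell$.
\end{proposition}

\begin{proof}
Let $z$ be a Frobenius element which is central in~$\pi/\Pi$.
Then $\pi/\Pi$ is a finite union of cosets $\{ yz^t \mid t \in \Zhat \}$ with $y$ a Frobenius element.
Fix such a~$y$.
We must show that, for almost all $t \in \Zhat$, the element $\rho_\ell(yz^t)$ has eigenvalue~$1$ for infinitely many~$\ell$.

Since $\rho_\ell(y)$ and $\rho_\ell(z)$ commute, they can be triangularised simultaneously.
There are only finitely many ways to match the roots of $P_y$ with those of~$P_z$.
So we can number these roots $\alpha_1, \dotsc, \alpha_n$ and $\beta_1, \dotsc, \beta_n$ in such a way that, for infinitely many $\ell$, the pairs $(\alpha_r, \beta_r)$ reduce modulo some prime above $\ell$ to the joint eigenvalues of $\rho_\ell(y)$ and~$\rho_\ell(z)$.
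Put $\alpha = \alpha_1$ and $\beta = \beta_1$.
A congruence which holds modulo infinitely many primes is an equality, and we use this twice.

First, $y^a \equiv z^b \pmod \Pi$ for some positive integers $a$ and $b$, so $\alpha^a = \beta^b$.
Secondly, by~(Ch), for each large integer $m$ the element $yz^m$ is congruent modulo $\Pi$ to a Frobenius element, whose polynomial must have the roots~$\alpha_r \beta_r^m$.
Hence for \emph{every} $\ell$ and every prime $\lambda$ of $\Qbar$ above $\ell$, the reduction of $\alpha\beta^m$ is an eigenvalue of~$\rho_\ell(yz^m)$.
The numbers $\alpha$ and $\beta$ are units at $\lambda$, so by continuity this remains true when $m$ is replaced by any $t \in \Zhat$.

Choose $\gamma$ with $\gamma^a = \beta$.
Then $\alpha = \xi\gamma^b$ with $\xi^a = 1$, and our eigenvalue is the reduction of~$\xi\gamma^{b+at}$.
For the primes $r \nmid a$, the events $r \mid b + at$ are independent and have probability~$1/r$.
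So almost surely $b + at$ is divisible by infinitely many primes, and has non-zero image in $\Z_r$ for each $r \mid a$.
Fix such a $t$ and write $b + at = u_0 u$, where $u_0$ is a positive integer and $u \in \Zhat$ is invertible modulo~$a$.
Choose an $a$-th root of unity $\eta$ with $\eta^u = \xi$, and put $\delta = \eta\gamma^{u_0}$.
Then our eigenvalue is $(\delta \bmod \lambda)^u$.

Since $\beta$ is not a root of unity, nor is~$\delta$.
By Schinzel's theorem on primitive divisors~\cite{Sch}, for every large $r$ there is a prime of $\Q(\delta)$ modulo which $\delta$ has order exactly~$r$.
Its residue characteristic $\ell$ tends to infinity with~$r$.
Taking for $r$ the infinitely many primes which divide $u$, we get infinitely many $\ell$ for which $\rho_\ell(yz^t)$ has eigenvalue~$1$.
\end{proof}

\subsection{Counting in a coset}

In this subsection we fix an ultrafilter such that $F$ contains $\Qbar$ and $H \neq 1$.
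Let $\Fdiv$ be the group of elements of $F^\times$ which are $m$-th powers in $F^\times$ for every $m \geq 1$.
It contains~$\Qbar^\times$.
Since it contains all roots of unity, it contains all the $m$-th roots of each of its elements.

The use of an element with the largest possible number of eigenvalues to split a torus is taken from Serre's method of Frobenius tori~\cite{Ser81}.

\begin{lemma} \label{lem:coset-count}
Let $y, u \in \Gamma$ be semisimple elements whose eigenvalues lie in $\Fdiv$, with $u$ central in~$\Gamma$.
Suppose that no element of $yH(\Omega)$ has more distinct eigenvalues than~$y$.
Write $g = uy = (g_\ell)$.
Then for most $\ell$, the number of elements of $g_\ell N_\ell$ with eigenvalue~$1$ is $\gg \lvert N_\ell \rvert / \ell$.
\end{lemma}

\begin{proof}
By \cite{Ste}~Theorems~7.2 and~7.5, every automorphism of $H_\Omega$ preserves a Borel subgroup, and every semisimple automorphism preserves a Borel subgroup together with one of its maximal tori.
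Let $B \supset T$ be such a pair normalised by $y$, and let $U$ be the unipotent radical of~$B$.
Let $R$ be the identity component of the centraliser of $y$ in~$T$.
The sum $\nu$ of the positive coroots is a cocharacter of $R$, so $R \neq 1$.

The torus $R$ acts by scalars on each eigenspace of $y$, for otherwise a general element of $yR$ would have more eigenvalues than~$y$.
These eigenspaces are defined over $F$, so $R$ is a subtorus of a split $F$-torus.
Hence $R$ is defined over $F$ and split, and $\nu$ is defined over~$F$.
So is $U$, because it is the subgroup of $H$ contracted to the identity by conjugation by~$\nu$.

The elements $g$ and $y$ induce the same automorphism of~$H$.
Every element of $gH$ normalises a Borel subgroup, so is $H$-conjugate to an element of~$gB$.
Conjugation by $g$ permutes the simple roots, so it has finite order on $T$, and therefore
\[ T = R \cdot \{ g^{-1} t g t^{-1} \mid t \in T \}. \]
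It follows that every element of $gH$ is $H$-conjugate to some $gsw$ with $s \in R$ and $w \in U$.
Conjugating by $\nu$ and passing to the limit shows that $gsw$ has the same eigenvalues as~$gs$.

These eigenvalues have the form $\alpha\chi(s)$, where $\alpha \in \Fdiv$ is an eigenvalue of $g$ and $\chi$ is a character of~$R$.
At least one of the $\chi$ is non-trivial.
So the set of $s \in R$ for which $gs$ has eigenvalue~$1$ is a non-empty finite union of cosets $s_0 R'$ of subtori of~$R$.
Because $R$ is split and $\Fdiv$ is closed under taking roots, we can choose each $s_0$ to have coordinates in~$\Fdiv$.
Then $s_0$ lies in a divisible subgroup of $H(F)$, so $s_0 \in N$.

We have shown that the set of elements of $gH$ with eigenvalue~$1$ is the union of the images of finitely many $F$-morphisms
\[ \psi : H \times R' \times U \to gH, \qquad (h, s, w) \mapsto h \, g s_0 s w \, h^{-1}. \]
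This set is non-empty and is cut out by one equation.
So one of the morphisms $\psi$ has image of dimension at least $\dim H - 1$.
Its source $Y$ is geometrically irreducible.
On a dense open $F$-subset $Y^\circ$ of $Y$, the fibres of $\psi$ have dimension at most $\dim Y - \dim H + 1$.

The set $N \times (R'(F) \cap N) \times U(F)$ is a subgroup of finite index in $Y(F)$, and $\psi$ maps it into~$gN$.
It is the ultraproduct of sets which, for most $\ell$, have $\gg \ell^{\dim Y}$ elements.
Only $O(\ell^{\dim Y - 1})$ of these lie outside $Y^\circ_\ell$, and each fibre in $Y^\circ_\ell$ contains $O(\ell^{\dim Y - \dim H + 1})$ of them.
So their images give $\gg \ell^{\dim H - 1}$ elements of $g_\ell N_\ell$ with eigenvalue~$1$.
\end{proof}

The next lemma will allow us to write every coset of $N$ in the form required by Lemma~\ref{lem:coset-count}.

\begin{lemma} \label{lem:central}
There is a Frobenius element $z$, central in $\pi/\Pi$, whose image in $\Gamma$ lies in $cN$ for some $c$ which is central in $\Gamma$ and semisimple with eigenvalues in~$\Qbar$.
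\end{lemma}

\begin{proof}
Start with any Frobenius element $z$ which is central in~$\pi/\Pi$.
We will replace it by powers several times.
Let $d$ be the order of the centre of~$H$.

Since $H$ is semisimple, we may assume that $z$ acts on $H$ as conjugation by some $h \in H(\bar{F})$.
The Galois conjugates of $h$ differ from it by central elements, so $h^d \in H(F)$, and a further power of $h$ lies in~$N$.
So we may assume that the image of $z$ is $ch$, where $h \in N$ and $c \in \Gamma$ centralises~$H$.

For $x \in \Gamma$, the commutator $xcx^{-1}c^{-1}$ lies in $N$ and centralises~$H$.
So it lies in the centre of $H$, and $x$ commutes with~$c^d$.
After replacing $z$ by $z^d$, we may assume that $c$ is central in~$\Gamma$.

Let $\lambda$ be an eigenvalue of $c$ and $W \subset V \otimes \Omega$ its generalised eigenspace.
The semisimple group $H$ preserves $W$ and acts on it with determinant~$1$.
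Hence $\lambda^{\dim W} = \det(z \mid W)$, which is a product of roots of~$P_z$.
So $\lambda \in \Qbar \subset F$.
By Schur's lemma $c$ acts as a scalar on each irreducible $\Gamma$-submodule of $V$, so $c$ is semisimple.
\end{proof}

\subsection{The case of infinite geometric monodromy}

\begin{proposition} \label{prop:lower}
Suppose that $N_\ell \neq 1$ for all large~$\ell$.
There are a number field $E$ and a constant $\kappa > 0$ such that, for every large $\ell$ which splits completely in $E$ and every $g \in \Gamma_\ell$, the proportion of elements of $gN_\ell$ with eigenvalue~$1$ is at least~$\kappa/\ell$.
\end{proposition}

\begin{proof}
Suppose not.
Write $\Qbar$ as an increasing union of number fields~$E_m$.
We can choose increasing primes $\ell_m$, split completely in $E_m$, and elements $\tau_{\ell_m} \in \pi$ such that the proportion in $\rho_{\ell_m}(\tau_{\ell_m}) N_{\ell_m}$ is less than $1/(m\ell_m)$.
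Take a non-principal ultrafilter containing the set of the~$\ell_m$.
Every polynomial over $\Q$ splits in $F$, and $H \neq 1$, so the previous subsection applies.

Let $z$ and $c = (c_\ell)$ be given by Lemma~\ref{lem:central}.
For a sequence of integers $t = (t_\ell)$, put $c^t = (c_\ell^{t_\ell})$.
This element is central in $\Gamma$ and semisimple.
Its eigenvalues lie in $\Fdiv$, because every power of an $m$-th power in $\F_\ell^\times$ is an $m$-th power.

Let $\pi'$ be the open subgroup of $\pi$ topologically generated by $\Pi$ and~$z$.
For most $\ell$, the group $\rho_\ell(\pi')$ is generated by $N_\ell$ and $c_\ell$, and $\tau_\ell$ lies in one fixed coset $\mathcal{C}$ of~$\pi'$.
Among the Frobenius elements in $\mathcal{C}$, choose $y$ so that $P_y$ has as many distinct roots as possible.
We also write $y$ for its image in~$\Gamma$.
Then for a suitable sequence $t$,
\[ (\rho_\ell(\tau_\ell)) \in c^t y N. \]

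Frobenius elements are dense, so every element of $\rho_\ell(y) N_\ell$ is the image of a Frobenius element in~$\mathcal{C}$.
It therefore has at most as many distinct eigenvalues as $P_y$ has distinct roots.
The same bound holds on $yN$, and by Zariski density on~$yH(\Omega)$.

Some positive power of $y$ comes from $\pi'$, so is the product of a central semisimple element of $\Gamma$ and an element of~$N$.
Hence the unipotent part of this power lies in~$H$.
Since $F$ has characteristic zero, the unipotent part of $y$ itself lies in $H(F)$, and so in~$N$.
Thus we may replace $y$ by its semisimple part without changing its eigenvalues or the coset~$yN$.

Now Lemma~\ref{lem:coset-count} applies with $u = c^t$.
It shows that for most $\ell$ the proportion of elements of $\rho_\ell(\tau_\ell) N_\ell$ with eigenvalue~$1$ is $\gg 1/\ell$.
This contradicts the choice of the~$\tau_\ell$.
\end{proof}

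\begin{proof}[Proof of Theorem~\ref{thm:system-infinite}]
By Lemma~\ref{lem:dichotomy} and Proposition~\ref{prop:trivial-case}, we may assume that $N_\ell \neq 1$ for all large~$\ell$.

We use Serre's independence argument (\cite{Ser13}~Section~6).
For $\ell$ large in terms of $n$, a simple subquotient of $\GL_n(\F_\ell)$ whose order is divisible by $\ell$ is either cyclic of order $\ell$ or of Lie type in characteristic $\ell$, and no group has this form for two different primes $\ell \geq 5$.
By condition~(ii), every simple quotient of $N_\ell$ has order divisible by~$\ell$.
So after discarding finitely many primes, no two of the $N_\ell$ have a common simple quotient.
By Goursat's lemma, $\Pi \to \prod_\ell N_\ell$ is surjective.

Fix $\sigma_0 \in \pi$ and choose $\tau \in \Pi$ at random.
The events ``$\rho_\ell(\sigma_0 \tau)$ has eigenvalue~$1$'' are then independent.
By Proposition~\ref{prop:lower} the sum of their probabilities diverges, since the primes which split completely in $E$ have positive density.
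By the Borel--Cantelli lemma, almost surely infinitely many of these events occur.
Integrating over $\sigma_0$ gives the theorem.
\end{proof}

This completes the proofs of Theorems~\ref{thm:main-abelian} and~\ref{thm:main-cohomology}.

\section{Some examples} \label{sec:examples}

The first two examples explain why part~(b) of Theorem~\ref{thm:main-abelian} needs a different argument from the one used in characteristic zero.
The second also shows that Proposition~\ref{prop:codim-two} is sharp.
The third concerns the hypothesis of Theorem~\ref{thm:main-cohomology}.

\subsection*{Example 1: Homotheties}

Let $A$ be any non-zero abelian variety over~$K$, and let $\ell \neq p$ be prime to the degree of a polarisation.
If an element of $\Gal(K)$ acts on $A[\ell]$ as a scalar $a$, then the Weil pairing shows that $a^2$ lies in the subgroup of $\F_\ell^\times$ generated by~$p$.
When $\ell$ splits completely in $\Q(\zeta_m, p^{1/m})$, this subgroup has index at least~$m$.
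So the homotheties in the image of Galois have unbounded index in~$\F_\ell^\times$.
For the failure of the $\ell$-adic version of the theorem on homotheties, see Zarhin~\cite{Zar}.

\subsection*{Example 2: The adjoint representation}

Let $H = \PGL_2$ act on $W = \mathfrak{sl}_2$, and take $g_1 = g_2 = 1$.
Every element of $H$ fixes a non-zero vector, so nothing can be gained by considering the two elements of a pair separately.
The pairs which lie in a common Borel subgroup form a set of dimension~$5$ in $H \times H$.
So it is not enough to count the pairs which fail to generate: that gives only a proportion of order $1/\ell$, whose sum diverges.
The pairs which lie in a common maximal torus form a set of dimension~$4$, and each of them fixes the Lie algebra of the torus.
Hence $Z$ has codimension exactly~$2$.

This representation occurs in $H^2(E \times E)$ for a non-isotrivial elliptic curve $E$ over~$K$.
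Zero weights cannot be avoided by restricting to the first cohomology group, since B\"ultel~\cite{Bul} has shown that any faithful representation of a semisimple group occurs in the geometric monodromy of some abelian variety in positive characteristic.

\subsection*{Example 3: Weight zero}

Let $X$ be smooth and projective over $K$, and let $i = 2j$ with $0 \leq j \leq \dim X$.
The $j$-th power of a hyperplane class spans a Galois-invariant copy of $\Q_\ell/\Z_\ell$ in $H^{2j}(X_{\Kbar}, \Q_\ell/\Z_\ell(j))$ for every $\ell \neq p$.
So the group in Theorem~\ref{thm:main-cohomology} is infinite for every $e$ and every~$\sigma$.

\end{document}
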